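# The Worst Case of the Analytic Center Cutting Plane Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** The analytic center cutting plane method searches the unit cube of $\mathbb R^d$ for a point of a convex set that contains a ball of radius $\epsilon$. The best known bound on its number of cuts, from 1996, is $d^2/\epsilon^2$ up to a logarithm, and it has been open whether the method is polynomial in $d$ and $\log(1/\epsilon)$. We show that it is not. One oracle forces $2^d-1$ cuts at $\epsilon=2^{-4d-40}$, even when the centers are approximate. A second forces $d^2/\epsilon^2$ cuts, up to logarithmic factors, on the method with exact centers, so the 1996 bound has the right power of both parameters. Both constructions read the first-order conditions of the center as calibration equations, by which a family of cuts with a common apex acts through its size.

## 1 Introduction

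Many convex problems are accessible only through a separation oracle, as in column generation, Lagrangian relaxation and stochastic programming. A cutting plane method keeps a polytope that contains the solutions, queries a central point and adds the inequality that the oracle returns. The analytic center cutting plane method (ACCPM) queries the point that maximizes the product of the slacks, which a few Newton steps locate. Its basic performance measure is the number of cuts it needs when the solution set lies in $[0,1]^d$ and contains a ball of radius $\epsilon$. The volumetric center needs $O(d\log(d/\epsilon))$ cuts (Vaidya, 1996). For the analytic center the best bound is that of Goffin, Luo and Ye (1996), of order $d^2/\epsilon^2$ up to a logarithm. This is exponential in the number of digits of accuracy, and whether the fault lies with the analysis or with the method has remained open.

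A lower bound that decides the question must satisfy three conditions.

- (R1) The solution set is fixed in advance, and every answer is a valid cut through the query.
- (R2) The method starts from the bare cube. Redundant inequalities can displace an analytic center at will, but here the method has to generate each of them itself.
- (R3) The bound is large enough to be compared with $d^2/\epsilon^2$.

We combine two established pieces. The first is the optimality condition of the center, which has a counterpart in Schneider (2026), who fits probabilities by a sum of logarithms of linear forms over a cone and reads the first-order conditions as calibration equations. The radial equation says that the fit reproduces the number of events, wherever they occur. For the analytic center, it says that cuts through a common apex resist a contraction toward that apex with a force equal to their number. The second piece is the potential argument of Goffin, Luo and Ye, which we run backward. One cut removes only a logarithmic amount of potential, so an oracle can spend a family of old cuts to obtain a larger family of new ones. Repeating the exchange gives geometric growth.

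We make two contributions. First, ACCPM is not polynomial. It can need $2^d-1$ cuts when $\log(1/\epsilon)=O(d)$, and in fixed dimension it can need nearly $\log^d(1/\epsilon)$ cuts (Theorem 4.1). This holds for every way of choosing approximate centers.

Second, we determine the worst case. With exact centers it is $d^2/\epsilon^2$ up to logarithmic factors, whenever neither $d$ nor $1/\epsilon$ is smaller than a fixed power of $\log(d/\epsilon)$ (Theorem 4.2 and Corollary 4.3). In particular, no bound of the form $\mathrm{poly}(d)\,\epsilon^{-c}$ holds with $c<2$.

Section 2 defines the method and collects the properties of the center. Section 3 constructs the oracles, Section 4 states the bounds and Section 5 concludes. Appendix A contains the proofs.

### 1.1 Related literature

The method goes back to Sonnevend (1988) and Goffin, Haurie and Vial (1992). Bounds polynomial in $1/\epsilon$ were obtained by Nesterov (1995) for a proximal variant, by Goffin, Luo and Ye (1996) for the method studied here, and by Altman and Kiwiel (1996). Atkinson and Vaidya (1995) obtain a polynomial method by dropping cuts and modifying the rule for adding them. See Ye (1997), Goffin and Vial (2002) and Mitchell (2003) for surveys. We know of no earlier superpolynomial lower bound for the unmodified method. Resisting oracles are due to Nemirovski and Yudin (1983), whose bound of order $d\log(1/\epsilon)$ applies to all methods.

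The closest negative results concern other uses of the logarithmic barrier. Deza et al. (2006) bend the central path with exponentially many redundant constraints, which are part of their input. Allamigeon et al. (2018) show that log-barrier interior point methods are not strongly polynomial. In portfolio selection, Zimmert, Agarwal and Kale (2022) prove that follow-the-leader with a logarithmic barrier can have regret exponential in the dimension, and Jézéquel, Ostrovskii and Gaillard (2022) obtain optimal regret by adding a volumetric term. None of these results concerns the number of cuts.

The identities of Proposition 2.1 are classical for analytic centers. Schneider (2026), from whom we take the term calibration equations, uses similar identities as counting statements on a cone. The copies of Section 3.2 loosely resemble that paper's reading of a penalty as a set of phantom events.

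## 2 What the center reveals

### 2.1 Problem and method

Let $\Gamma\subseteq[0,1]^d$ be closed and convex and contain a Euclidean ball of radius $\epsilon$. At a query $q\notin\Gamma$ the oracle returns a *cut*, a nonconstant affine function $s$ with $s(q)=0$ and $s\ge0$ on $\Gamma$. The method keeps constraints $s_1,\dots,s_m\ge0$, initially the $2d$ walls of the cube, with *potential*
$$\Phi(x)=\sum_{i=1}^m\log s_i(x),\qquad \Phi^*=\max_x\Phi(x).$$
It queries the maximizer $q$, the *center*. It stops if $q\in\Gamma$ and otherwise appends the cut. Rescaling a constraint does not move the center, so we normalize cuts as is convenient.

We write $\mathcal T(d,\epsilon)$ for the largest number of cuts over all such sets and oracles. An *approximate center* is an interior point with $\Phi(q)\ge\Phi^*-1$. Every point with Newton decrement at most $0.8$ is one.

Our oracles follow a schedule and give arbitrary valid answers once it ends. No point is queried twice, so against a deterministic method their answers define an ordinary oracle. All scheduled cuts are strictly positive on $\Gamma$, which certifies $q\notin\Gamma$.

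### 2.2 The calibration equations

At the center, we say that constraint $i$ exerts the *force* $\partial_zs_i/s_i(q)$ on a variable $z$. The square of the force is its *curvature* in $z$. Put $\phi(u)=u-1-\log u\ge0$.

**Proposition 2.1** (Properties of the center). *Let $q$ be the center of $m$ constraints.*

1. *Calibration. The forces on each variable sum to zero. For every interior $x$,*
$$\sum_{i=1}^m\frac{s_i(x)}{s_i(q)}=m,\qquad \Phi^*-\Phi(x)=\sum_{i=1}^m\phi\Big(\frac{s_i(x)}{s_i(q)}\Big).$$
2. *Step size. After a cut through $q$, the new center $q'$ satisfies $s_i(q')\ge s_i(q)/3$ for all $i\le m$.*
3. *Price of a cut. Let $s$ be a cut through an interior point $\tilde q$ with $\Phi(\tilde q)\ge\Phi^*-\gamma$, and let $v$ be a point of the polytope with $s(v)>0$. Appending $s$ changes $\Phi^*$ by at least $\log\big(s(v)/(m+1)\big)-1-\gamma$.*
4. *Price in a flat direction. Let $s$ be a cut through $q$, and let the direction $u$ satisfy $\partial_us>0$ and $\sum_i(\partial_us_i/s_i(q))^2\le1/4$. Appending $s$ changes $\Phi^*$ by at least $\log\partial_us-1/4$.*

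By part 3, an oracle that has to lower the potential by a large amount makes many cuts on the way. Part 4 gives a lower price, which the sharp bound requires.

## 3 The oracles

### 3.1 A chain of scales

Let $\epsilon\le1/400$, $\beta=2\sqrt\epsilon$ and $\Gamma=[0,\beta^2/2]^d$. Put $W_t(x)=\beta+x_{t+1}$ for $t<d$, and $W_d=1$. The *chain oracle* runs through phases $t=1,\dots,d$. In phase $t$ it answers a query with $q_t>\beta$ by
$$s(x)=W_t(x)-\frac{W_t(q)}{q_t}\,x_t. \tag{3.1}$$
At a query with $q_t\le\beta$ it passes to the next phase, with the same query.

All cuts of phase $t$ contain the flat $\{W_t=x_t=0\}$. The next phase drives $W_t$ down to order $\beta$, and so shrinks all their slacks at once.

### 3.2 Variables, copies and pins

The second oracle faces exact centers. Fix integers $T$ and $1\le b\le\sqrt T$, and set
$$\ell=\lceil\log_2T\rceil,\qquad \tau=1/\ell,\qquad K=\ell^{24},\qquad \rho_j=K^{j/2-2}\sqrt{b/T},$$
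$$L=\lceil\log_2(K/\rho_0)\rceil,\qquad \omega=\tau^32^{-L},\qquad M_0=1,\qquad M_j=bK^j\quad(j\ge1).$$

A *thin variable* is a coordinate of the cube. A *wide variable* is the average $y=b^{-1}\sum_{i\in I}(2x_i-1)$ over its own group $I$ of $b$ coordinates. Every cut will depend on a group only through this average, so the center has equal coordinates within each group. We may therefore work with the variables themselves, and the walls of a wide variable contribute $b\log(1-y^2)$ to the potential, up to a constant.

The oracle begins by making the cut $y\ge0$, the *floor*, for each wide variable. This cut passes through the query. From then on all variables lie in $[0,1]$. A variable that is otherwise unused has the value $1/2$ at the center if it is thin, and $(2b+1)^{-1/2}$ if it is wide.

The wide variables include *drivers* $y_0$ and $y_{t,k}$, for $1\le t\le\ell^2+1$ and $1\le k\le L$. They define the scale forms
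$$W_t=2^{-L}+\sum_{k=1}^L2^{-k}y_{t+1,k}\ \in[2^{-L},1],\qquad 0\le t\le\ell^2 .$$
The cuts in which $W_t$ appears form the *reservoir* of $W_t$, and $N_t$ is their number. The oracle uses two elementary operations.

- A *copy* of an affine function $g$ with driver $y$ is the cut $g(x)-\dfrac{g(q)}{y(q)}\,y(x)$. Once $y$ is held near zero, it acts like the constraint $g\ge0$.
- To *pin* a variable $z$, the oracle takes an unused variable $u$ of the same kind and repeats the cut $z+u\le z(q)+u(q)$. It stops after making such a cut with threshold at most $\omega$ (wide) or $\omega\sqrt b$ (thin).

### 3.3 The tree of cuts

Fix a driver $y$, a scale form $W$ and an integer $h\ge0$. Consider a tree with levels $0,\dots,\ell$ and leaves at level $0$. A node of level $1$ has $bK$ children, and a higher node has $K$. Thus a node of level $j$ has $M_j$ leaves.

For each $j\le h$ there are $M_{j+3}/M_j$ *tree variables* of level $j$, thin if $j=0$ and wide otherwise. Within every node of level $j+3$ they are assigned, in order, to the descendants of level $j$. A node $A$ of level $j\le h$ thus has a variable $z_A$. It also has a sign $\sigma_A=\pm1$, which alternates from one node of level $j+3$ to the next. Nodes above level $h$ have no variable. Define
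$$F_A=\frac1W\Big(-y+\sum_{A'}\sigma_{A'}\,\rho_{\mathrm{level}(A')}\,z_{A'}\Big),$$
where the sum runs over those among $A$ and its ancestors that have a variable. The *$A$-cut* at the query $q$ is the affine function
$$s(x)=W(x)\big(F_A(x)-F_A(q)\big). \tag{3.2}$$
To *traverse* a leaf $A$, the oracle makes one $A$-cut. To traverse a node $A$ of level $j\ge1$, it traverses the children in order and then makes $M_j/\ell^2$ consecutive $A$-cuts, the *closing cuts* of $A$. We call all these *tree cuts*.

A cut on a variable that no other cut uses is cheap, but the dimension allows few such variables. The closing cuts move the center away from the earlier cuts of a subtree, and the alternating signs cancel the forces that remain. A variable can then be used again as if it were new.

### 3.4 The schedule

After the floors, the *tree oracle* proceeds as follows until it has made $T$ cuts.

*Start.* For each of $\ell^2bK^4$ unused thin variables $u$, make the cut $\theta(1+y_0)-u$, with $\theta$ chosen so that it passes through the query. Make $bK^4$ copies of $W_0$ with driver $y_0$. Pin $y_0$.

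*Epochs $t=1,\dots,\ell^2$.* Let $h$ be the largest integer with $bK^{h+4}\le N_{t-1}$. An epoch has $L$ stages, and each stage $k\ge2$ has its own tree variables.

- *Stage 1* uses the driver $y_{t,1}$. Make $4b$ copies of $W_t$. For each tree variable $z$ of the epoch with level $1\le j\le h$, make $\ell^2M_j$ copies of $z$ and as many of $1-z$. Pin $y_{t,1}$.
- *Stage $k=2,\dots,L$* traverses the tree with driver $y_{t,k}$ and scale form $W_t$, up to the first query with $y_{t,k}<\tau$. Then pin the driver and the tree variables of the stage.

All variables are allocated in advance, with tree variables for every level below $\ell$. Put $\delta=\omega/(20\ell)$. The solution set $\Gamma$ is the part of the cube on which

- the wide tree variables lie in $[3\ell\delta,3\ell\delta+\delta]$,
- the other wide variables lie in $[\delta,2\delta]$,
- the thin variables lie in $[0,\delta\sqrt b]$.

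## 4 Complexity bounds

### 4.1 The method is not polynomial

**Theorem 4.1** (Exponential lower bound). *Let $d\ge1$ and $\epsilon\le1/400$. The chain oracle is valid for $\Gamma=[0,2\epsilon]^d$. If the method queries approximate centers, chosen in any way, and stops after $T$ cuts, then*
$$T+1\ \ge\ \left(\frac{\log\big(1/(10\sqrt\epsilon)\big)}{\log\big(82(T+2d)\big)}\right)^{d}. \tag{4.1}$$

1. *Growing dimension. At $\epsilon=2^{-4d-40}$, $T\ge2^d-1$.*
2. *Fixed dimension. For each $d$ there is $c_d>0$ with $T\ge c_d\big(\log(1/\epsilon)/\log\log(1/\epsilon)\big)^d$ for all small $\epsilon$.*

Part 1 excludes every bound polynomial in $d$ and $\log(1/\epsilon)$. Part 2 shows that the linear dependence on $\log(1/\epsilon)$ of the volumetric method fails for ACCPM already in the plane.

### 4.2 The worst case

**Theorem 4.2** (Sharp lower bound). *Let $T$ exceed an absolute constant, $1\le b\le\sqrt T$ and $\ell=\lceil\log_2T\rceil$. The set $\Gamma$ of Section 3.4 lies in a cube of dimension at most $b\,\ell^{99}$ and contains a ball of radius $b\,T^{-1/2}\ell^{-77}$. The tree oracle is valid for it and forces the method with exact centers to make at least $T$ cuts.*

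**Corollary 4.3** (Worst-case number of cuts). *There is an absolute constant $C$ such that, whenever $d/\epsilon\ge C$ and $\min(d,1/\epsilon)\ge\log^C(d/\epsilon)$,*
$$\frac{d^2}{\epsilon^2\log^C(d/\epsilon)}\ \le\ \mathcal T(d,\epsilon)\ \le\ C\,\frac{d^2}{\epsilon^2}\log\frac1\epsilon .$$

The upper bound is that of Goffin, Luo and Ye (1996), and the lower bound is new. Already in dimension polylogarithmic in $1/\epsilon$, the method can need $\epsilon^{-2+o(1)}$ cuts, whereas the volumetric method needs polylogarithmically many.

## 5 Conclusion

The analytic center cutting plane method is not polynomial, and its 1996 complexity bound is sharp up to logarithms. The cause is that old cuts keep their weight in the potential after they have become redundant. An oracle can use that weight to obtain more cuts than it spends.

The results have limits. They concern central cuts, none of which is dropped, and an oracle that may return any valid cut. Theorem 4.2 assumes exact centers, and we have not optimized its logarithmic factors. We do not know whether the power $d$ in Theorem 4.1(2) is sharp.

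## Appendix A Proofs

### A.1 Proofs for Section 2

*Proof of Proposition 2.1.* (1) The gradient of $\Phi$ vanishes at $q$. Its inner product with $x-q$ is $\sum_i(s_i(x)/s_i(q)-1)$, which gives both identities.

(2) Put $u_i=s_i(q')/s_i(q)$. Part 1 at $q$ gives $\sum_{i\le m}u_i=m$. Part 1 at $q'$, evaluated at the point $q$ where the new cut vanishes, gives $\sum_{i\le m}1/u_i=m+1$. Hence the nonnegative terms $u_i+1/u_i-2$ sum to one, and $u_i\ge1/3$.

(3) At $x=\tilde q+(v-\tilde q)/(m+1)$, each old slack is at least $m/(m+1)$ times its value at $\tilde q$, and $s(x)=s(v)/(m+1)$. Use $m\log(m/(m+1))\ge-1$.

(4) Evaluate the new potential at $q+u$. Use part 1 and $\phi(1+a)\le a^2$ for $|a|\le1/2$. ∎

### A.2 Proofs for Section 4.1

*Proof of Theorem 4.1.* Note that $\beta\le1/10$ and $\beta^2/2=2\epsilon$. In (3.1), $W_t(q)/q_t<2/\beta$ and $W_t\ge\beta$, so $s>0$ on $\Gamma$. A query in $\Gamma$ passes through all remaining phases, so all phases end. Let $n_t$ be the number of cuts in phase $t$, with $n_0=0$. Let $\Phi_0$ be the potential at the beginning of phase $t$.

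*Price.* Let $q$ be a query at which a cut of phase $t<d$ is made. All cuts so far are nondecreasing in $x_{t+1}$. If $q_{t+1}<1/10$, raising it to $1/2$ gains more than $\log(1/0.36)>1$ from the two walls, which is impossible at an approximate center. Thus $W_t(q)\ge1/10$, and this is trivial for $t=d$.

Let $v$ be $q$ with its first $t$ coordinates set to zero. Then $v$ lies in the polytope and $s(v)=W_t(q)$. By Proposition 2.1(3), the phase ends with
$$\Phi^*\ge\Phi_0^*-n_t\log\big(10\mathrm e^2(T+2d)\big).$$

*Loss of potential.* The phase ends at a query with $q_t\le\beta$. The only constraints of $\Phi_0$ that contain $x_t$ are its two walls and the cuts of phase $t-1$. The latter have slack at most $W_{t-1}(q)\le2\beta$ at $q$. Raising $q_t$ to $1/2$ brings each of these slacks to at least $0.4$, and multiplies the product of the two walls by at least $1/(4\beta)$. Therefore
$$\Phi_0(q)\le\Phi_0^*-(n_{t-1}+1)\log\frac1{5\beta}.$$
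Each cut of phase $t$ has slack at most $1.1$, so $\Phi^*\le\Phi(q)+1\le\Phi_0(q)+n_t\log1.1+1$.

Combining these bounds gives
$$(n_t+1)\log\big(82(T+2d)\big)\ge(n_{t-1}+1)\log\frac1{5\beta},$$
and iteration gives (4.1).

For part 1, suppose $T<2^d-1$. Then $82(T+2d)\le2^{d+8}$ and $1/(10\sqrt\epsilon)\ge2^{2d+16}$, so (4.1) gives $T+1\ge2^d$, a contradiction. For part 2, either $T\ge\log^d(1/\epsilon)$, or the denominator in (4.1) is $O_d(\log\log(1/\epsilon))$. ∎

### A.3 Auxiliary results for Section 4.2

Throughout, $T$ is large and fewer than $T$ cuts have been made. We argue by induction over the epochs. In epoch $t$ we write $N=N_{t-1}$ and assume $bK^4\le N\le T$. This holds for $t=1$, and Lemma A.5 propagates it. The definitions give
$$2\le L\le\ell,\qquad \frac{20}T\le\omega\le\rho_0\le\frac{1}{K^2\sqrt b},\qquad \sum_{j\le h}\rho_j\le2K^{-4}. \tag{A.1}$$

The construction uses at most $3\ell^4K^3$ wide variables and at most $\ell^2bK^4+2\ell^3bK^3$ thin ones. Its dimension is therefore at most $b\ell^{99}$, and there are at most $2T$ constraints.

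The subtree of a node of level $j$ makes exactly $M_j(1+j/\ell^2)\le2M_j$ cuts. Since $M_\ell>T$, no traversal is ever completed.

**Lemma A.1** (Validity and price). *Suppose that every copy so far was made at a query where its driver was at least $\tau$.*

1. *At every query of a traversal in epoch $t$, $1/4\le W_t\le1$.*
2. *Every cut in the reservoir of $W_t$ is a positive multiple of $W_t-J$, where $J$ is a linear form in the variables of epoch $t$ (in $y_0$ if $t=0$). On $\Gamma$, and on the polytope once these variables are pinned, $|J|\le4\tau^22^{-L}$.*
3. *Every cut is positive on $\Gamma$. Copies and tree cuts are at least $1/T$ on $\Gamma$ and at most $5$ on the polytope.*
4. *Each copy or tree cut lowers $\Phi^*$ by at most $2\ell$. If $n$ consecutive such cuts are appended to a system with potential $\Phi_0$, the resulting center $q$ satisfies $\Phi_0^*-\Phi_0(q)\le3\ell n$.*

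*Proof.* A tree cut has the form $\theta W_t-y_{t,k}+\sum\pm\rho_jz$ with $\theta=-F_A(q)$. It is made when $y_{t,k}(q)\ge\tau$, so $\theta\ge\tau/2$ by (A.1). In a copy, the coefficient of the driver has absolute value at most $\ell$.

(1) Let $y=y_{t+1,1}$. Its floor and all cuts of the reservoir exert positive forces on $y$, and each of the $4b$ copies of $W_t$ exerts at least $1/2$. The walls exert $-2by/(1-y^2)$. Calibration gives $y\ge1-y^2$, so $y>1/2$ and $W_t\ge1/4$.

(2) In both situations the wide variables in $J$ are at most $\omega$ and the thin ones at most $\omega\sqrt b$. A copy then has $|J|\le\ell\omega$. By (A.1), a tree cut has $|J|\le2\omega/\theta\le4\ell\omega=4\tau^22^{-L}$.

(3) Floors are positive on $\Gamma$. The initial cuts on thin variables have $\theta\ge1/4>\delta\sqrt b$, so they are positive too.

The first threshold of a pin is at least the value of the unused variable, which exceeds $\omega$ (wide) or $\omega\sqrt b$ (thin). By Proposition 2.1(2), applied to the floors or lower walls of $z$ and $u$, each threshold is at least one third of the preceding one. All thresholds thus exceed $\omega/3$, or $\omega\sqrt b/3$, whereas $z+u\le4\ell\delta=\omega/5$, or $z+u\le2\delta\sqrt b$, on $\Gamma$.

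On $\Gamma$, a copy of $z$ is at least $3\ell\delta-2\ell\delta=\omega/20$, and a copy of $1-z$ is at least $1/2$. By part 2, a cut of a reservoir is at least $\tau2^{-L}/4$ there. All these values are at least $1/T$. On the polytope copies are at most $1$. Tree cuts are at most $5$, because part 1 gives $\theta\le4(1+2K^{-4})$.

(4) Proposition 2.1(3), with $v\in\Gamma$, bounds the price by $1+\log(2T+1)+\log T\le2\ell$. Hence $\Phi_0(q)\ge\Phi_0^*-2\ell n-n\log5$. ∎

**Lemma A.2** (Draining a reservoir). *Let $\Phi_0$ be the potential at the beginning of stage $k$ of epoch $t$. Every interior point $x$ of that polytope with $y_{t,k}(x)<\tau$ satisfies*
$$\Phi_0^*-\Phi_0(x)\ge N(\log2-3\tau). \tag{A.2}$$
*Moreover, every copy is made at a query where its driver is at least $\tau$.*

*Proof.* The drivers $y_{t,k'}$ with $k'<k$ are pinned. By Lemma A.1(2), each cut of the reservoir of $W_{t-1}$ therefore satisfies
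$$(W_{t-1}-J)(x)\le2^{-k}(1+\tau)+\omega+4\tau^22^{-L}\le2^{-k}(1+2\tau).$$
Raise $y_{t,k}$ to $1-\tau$. This adds at least $2^{-k}(1-2\tau)$ to $W_{t-1}$, and so multiplies each of the $N$ slacks by at least $2/(1+2\tau)$. The floor gains, and the walls lose at most $b\log\ell\le\tau N$. No other constraint of $\Phi_0$ contains $y_{t,k}$, which proves (A.2).

Stage 1 makes at most $5\ell^3bK^{h+3}\le N/\ell^2$ copies. By Lemma A.1(4), $\Phi_0^*-\Phi_0(q)\le3N/\ell$ at each of its queries before the pin. By (A.2) the driver is then at least $\tau$. This is an induction over the copies, since Lemma A.1 is used only for those already made.

The start is similar. Raising $y_0$ from below $\tau$ to $1/2$ multiplies each of the $\ell^2bK^4$ initial slacks by at least $1.5/(1+\tau)$, and the walls lose at most $b\log(4/3)$. The gain is at least $\ell^2bK^4/3$, which exceeds the bound $3\ell bK^4$ of Lemma A.1(4). ∎

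The next two lemmas concern one traversal, with driver $y=y_{t,k}$ and $W=W_t$. For a tree cut put $\tilde s=s/W$, so that $\tilde s/4\le s\le\tilde s$ at the queries. Let $s$ belong to the subtree of a node $A$ of level $j\ge1$. Then $\tilde s-F_A$ is a constant plus at most one term $\pm\rho_iz/W$ for each level $i<j$, and $z/W\in[0,4]$. Thus, for any two queries $q,q'$ of the traversal,
$$\big|\tilde s(q')-\tilde s(q)-F_A(q')+F_A(q)\big|\le5\rho_{j-1}. \tag{A.3}$$
Call a completed node $A$ of level $j\ge1$ *clear* if every cut from the subtrees of its children satisfies $\tilde s\ge\rho_j/\ell^5$ at all later queries of the traversal.

**Lemma A.3** (Reuse of a variable). *Let $B$ be a node of level $j\le h$, and suppose that all nodes of positive level completed before $B$ begins are clear. At every query during the traversal of $B$, the tree cuts made before $B$ began exert on $z_B$ a net force of absolute value at most $M_j$. Their total curvature in $z_B$ is at most $M_j$.*

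*Proof.* Let $B_1,B_2,\dots$ be the earlier nodes that use the variable $z_B$, listed backward in time. They lie in consecutive nodes of level $j+3$, and their signs alternate. The cuts in question are those of their subtrees. Each subtree has the same number of cuts, at most $2M_j$, and each cut has the coefficient $\pm\rho_j$ on $z_B$.

Let $p(a)\ge j+3$ be the highest level at which the ancestors of $B_a$ and $B$ differ. The ancestor of $B_a$ at that level is complete, hence clear. At the current query $q$, therefore,
$$\tilde s(q)\ge\rho_{p(a)}/\ell^5\quad\text{for every cut $s$ of the subtree of }B_a. \tag{A.4}$$

*Curvature.* The nodes $B_a$ with $p(a)=p$ lie in one node of level $p+1$, so there are at most $K^{p-j-2}$ of them. Since $\rho_p^2=K^{p-j}\rho_j^2$, the total curvature is at most
$$\sum_{p}K^{p-j-2}\cdot2M_j\cdot\frac{16\rho_j^2\ell^{10}}{\rho_p^2}\le\frac{32\,\ell^{11}}{K^2}M_j\le M_j .$$

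*Net force.* Let $Y_a$ be the sum of $1/\tilde s(q)$ over the subtree of $B_a$. The net force has absolute value at most $4\rho_j\big|\sum_a(-1)^aY_a\big|$. Pairing consecutive terms in the two possible ways gives
$$\Big|\sum_a(-1)^aY_a\Big|\le Y_1+\sum_a(Y_{a+1}-Y_a)_+ .$$
By (A.4), $Y_1\le2M_j\ell^5/\rho_{j+3}$.

Let $r=r(a)$ be the highest level at which the ancestors of $B_{a+1}$ and $B_a$ differ. Then $j+3\le r\le p(a+1)$. Let $A$ be their common ancestor of level $r+1$. Take a cut $s$ from the subtree of $B_{a+1}$ and a cut $s'$ from that of $B_a$, the latter made at the query $q'$. Then $\tilde s(q')>0=\tilde s'(q')$. Applying (A.3) to both cuts gives $\tilde s'(q)-\tilde s(q)\le10\rho_r$, and hence
$$\frac1{\tilde s(q)}-\frac1{\tilde s'(q)}\le\frac{10\rho_r}{\tilde s(q)^2}.$$
Match the cuts of the two subtrees one to one and use (A.4). This yields
$$(Y_{a+1}-Y_a)_+\le20M_j\ell^{10}\rho_{r(a)}/\rho_{p(a+1)}^2 .$$

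If $r(a)=r$, then $B_{a+1}$ is the last user of $z_B$ within its ancestor of level $r$. If also $p(a+1)=p$, that ancestor lies in the ancestor of $B$ of level $p+1$. So at most $K^{p+1-r}$ indices $a$ have given values $(r,p)$. Since $K^{p-r}\rho_r/\rho_p^2=1/\rho_r$,
$$\sum_a(Y_{a+1}-Y_a)_+\le\sum_{r\ge j+3}\ \sum_{r\le p<\ell}\frac{20M_jK\ell^{10}}{\rho_r}\le\frac{40M_jK\ell^{11}}{\rho_{j+3}} .$$
The net force is thus at most $161\,\ell^{11}K^{-1/2}M_j=161M_j/\ell\le M_j$. ∎

**Lemma A.4** (Closing cuts). *Every completed node of positive level is clear.*

*Proof.* We use induction on the time of completion. Let $A$ have level $j\ge1$, and let $q'$ and $q''$ be the queries at which its first and last closing cuts are made. Put $\Delta=F_A(q'')-F_A(q')$. Each closing cut is positive at all later queries, so $F_A$ increases along the closing cuts. At $q''$ the $M_j/\ell^2-1$ earlier ones therefore have slack at most $\Delta$, and
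$$\frac{M_j/\ell^2-1}{\Delta}\le S,\qquad S=\sum_s\frac1{s(q'')}, \tag{A.5}$$
where the sum is over the cuts of the subtree of $A$ made before $q''$. We bound $S$ by calibration.

*Case $j\le h$.* Put $z=z_A$ and $\kappa=\ell^2M_j$. Since $y_{t,1}$ is pinned, the copies of $z$ and $1-z$ have slacks $z-\eta_i$ and $1-z-\eta_i'$, with $\eta_i,\eta_i'\in[0,0.01]$. There are $\kappa$ of each kind. The other constraints that contain $z$ are its floor and walls, the cuts of Lemma A.3, and the cuts of the subtree of $A$.

When $A$ begins, the last group is empty. If $z\ge0.6$, the copies exert a net force at most $-0.8\kappa$, and the remaining forces sum to at most $2+M_j$. If $z\le0.4$, the copies exert at least $0.8\kappa$, and the remaining forces sum to at least $-b-M_j$. Both contradict calibration, so $z\in(0.4,0.6)$ at that time.

Suppose that $z(q'')\notin[1/4,3/4]$. Then the $\kappa$ copies on one side have at most $2/3$ of the slack they had when $A$ began. Proposition 2.1(1) and Lemma A.1(4) give $\kappa\,\phi(2/3)\le6\ell M_j$, which is false for large $\ell$. So $z(q'')\in[1/4,3/4]$.

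The cuts of the subtree all have the same coefficient $\sigma_A\rho_j$ on $z$. Calibration at $q''$ now gives
$$\rho_jS\le\kappa/0.24+4+4b+M_j\le5\kappa .$$
By (A.5), $\Delta\ge\rho_j/(6\ell^4)$.

*Case $j>h$.* Every tree cut has coefficient $-1$ on $y$. The only positive forces on $y$ come from its floor, its lower walls and the reservoir of $W_{t-1}$, and the walls together exert a negative force. At $q''$ we have $y\ge\tau$. By Lemma A.1(2), $W_{t-1}-J\ge2^{-k}\tau$, so each cut of the reservoir exerts at most $\ell$. Hence $S\le(N+1)\ell$, and (A.5) gives $\Delta\ge M_j/(3N\ell^3)$.

The choice of $h$ gives $K^{j/2}>K^{-2}\sqrt{N/b}$. Therefore
$$M_j/N\ge K^{j/2-2}\sqrt{b/N}\ge\rho_j,$$
and again $\Delta\ge\rho_j/(6\ell^4)$.

In both cases, every later query $q$ has $F_A(q)>F_A(q'')$. A cut $s$ from the subtree of a child of $A$ has $\tilde s(q')>0$. By (A.3),
$$\tilde s(q)\ge\Delta-5\rho_{j-1}\ge\frac{\rho_j}{6\ell^4}-\frac{5\rho_j}{\ell^{12}}\ge\frac{\rho_j}{\ell^5}.\qquad∎$$

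**Lemma A.5** (Growth of the reservoirs). *If epoch $t$ is completed, then $N_t\ge(1+1/\ell)N_{t-1}$.*

*Proof.* Consider the cut at a leaf with thin variable $z$. By Lemmas A.3 and A.4, earlier cuts exert a net force at most $1$ on $z$ and have curvature at most $1$. Calibration gives $|1/z-1/(1-z)|\le1$, so $z\in[1/3,2/3]$. Including the two walls, the curvature in $z$ is at most $16$. Apply Proposition 2.1(4) to a step of length $1/8$ in $z$, in the direction of the sign of the leaf. The cut lowers $\Phi^*$ by at most $\log(11/\rho_0)$.

Let the traversal of stage $k\ge2$ make $n$ cuts, starting from the potential $\Phi_0$. The $M_j/\ell^2$ closing cuts of a node come after its $M_j$ leaves. Each level $j\ge1$ thus contributes at most $n/\ell^2$ cuts, and there are at most $n/\ell$ closing cuts in all. Each costs at most $2\ell$ by Lemma A.1(4). At the end of the traversal,
$$\Phi^*\ge\Phi_0^*-n\log(11/\rho_0)-2n .$$
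The final query has $y_{t,k}<\tau$, so (A.2) and Lemma A.1(3) give
$$\Phi^*\le\Phi_0^*-N(\log2-3\tau)+n\log5 .$$
For large $\ell$ it follows that $n\log(\ell/\rho_0)\ge N(\log2-3\tau)$.

All tree cuts of the $L-1$ traversals belong to the reservoir of $W_t$. Since $L\le\ell$,
$$(L-1)(\log2-3\tau)\ge\log(K/\rho_0)-4\ge\log(\ell/\rho_0)+1 .$$
The claim follows because $\log(\ell/\rho_0)\le\ell$. ∎

### A.4 Proofs for Section 4.2

*Proof of Theorem 4.2.* By Lemmas A.1 and A.2, every scheduled cut passes through the query and is positive on $\Gamma$. The method therefore cannot stop while the schedule runs. If the schedule ended with fewer than $T$ cuts, Lemma A.5 would give
$$N_{\ell^2}\ge(1+1/\ell)^{\ell^2}N_0\ge2^\ell\ge T,$$
a contradiction. The dimension was bounded in Appendix A.3.

A wide variable has a gradient of norm $2/\sqrt b$, so its interval in $\Gamma$ is a slab of width $\delta\sqrt b/2$. This slab lies near the center of the cube of its group. A thin variable has an interval of length $\delta\sqrt b$. Hence $\Gamma$ contains a ball of radius
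$$\frac{\delta\sqrt b}4=\frac{2^{-L}\sqrt b}{80\,\ell^4}\ge\frac{\rho_0\sqrt b}{160\,\ell^4K}=\frac{b}{160\,\ell^{76}\sqrt T}\ge\frac b{\ell^{77}\sqrt T}.\qquad∎$$

*Proof of Corollary 4.3.* For the lower bound put
$$\lambda=\lceil2\log_2(d/\epsilon)\rceil,\qquad b=\lfloor d/\lambda^{99}\rfloor,\qquad T=\lfloor b^2\epsilon^{-2}\lambda^{-154}\rfloor .$$
For large $C$ the hypotheses give $1\le b\le\sqrt T$ and $\ell\le\lambda$. They also give $T\ge d^2\epsilon^{-2}\lambda^{-352}/8$, which exceeds the constant of Theorem 4.2. That theorem yields an instance of dimension at most $d$ with a ball of radius at least $\epsilon$. Multiply it by a cube to reach dimension $d$. The added coordinates stay at $1/2$ and do not affect the run.

For completeness we recall the upper bound of Goffin, Luo and Ye (1996). Give the cuts unit normals $a_k$. Their slacks are at most $\sqrt d$, so after $k$ cuts the Hessian of $-\Phi$ dominates $V_k=8I+d^{-1}\sum_{i\le k}a_ia_i^\top$. Put $w_k^2=a_k^\top V_{k-1}^{-1}a_k\le1/8$.

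At distance $r$ from the center in the Hessian norm, Proposition 2.1(1) gives $\Phi\le\Phi^*-r+\log(1+r)$, and the next cut is at most $rw_k$. Since $r(1+r)\mathrm e^{-r}\le1$, the $k$th cut changes $\Phi^*$ by at most $\log w_k$.

From $\det V_k=(1+w_k^2/d)\det V_{k-1}$ and the trace of $V_k$,
$$\sum_{i\le k}w_i^2\le2d^2\log\big(1+k/(8d^2)\big).$$
All slacks at the center of the ball are at least $\epsilon$, so $\epsilon^{2d+k}\le2^{-2d}\prod_{i\le k}w_i$. The arithmetic–geometric mean inequality gives
$$\epsilon^2\le\frac{d/2+2d^2\log\big(1+k/(8d^2)\big)}{2d+k},$$
and hence $k=O\big(d^2\epsilon^{-2}\log(1/\epsilon)\big)$. ∎

## References

Allamigeon, X., P. Benchimol, S. Gaubert and M. Joswig (2018). Log-barrier interior point methods are not strongly polynomial. *SIAM Journal on Applied Algebra and Geometry* 2, 140–178.

Altman, A. and K. C. Kiwiel (1996). A note on some analytic center cutting plane methods for convex feasibility and minimization problems. *Computational Optimization and Applications* 5, 175–180.

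Atkinson, D. S. and P. M. Vaidya (1995). A cutting plane algorithm for convex programming that uses analytic centers. *Mathematical Programming* 69, 1–43.

Deza, A., E. Nematollahi, R. Peyghami and T. Terlaky (2006). The central path visits all the vertices of the Klee–Minty cube. *Optimization Methods and Software* 21, 851–865.

Goffin, J.-L., A. Haurie and J.-P. Vial (1992). Decomposition and nondifferentiable optimization with the projective algorithm. *Management Science* 38, 284–302.

Goffin, J.-L., Z.-Q. Luo and Y. Ye (1996). Complexity analysis of an interior cutting plane method for convex feasibility problems. *SIAM Journal on Optimization* 6, 638–652.

Goffin, J.-L. and J.-P. Vial (2002). Convex nondifferentiable optimization: a survey focused on the analytic center cutting plane method. *Optimization Methods and Software* 17, 805–867.

Jézéquel, R., D. M. Ostrovskii and P. Gaillard (2022). Efficient and near-optimal online portfolio selection. arXiv:2209.13932.

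Mitchell, J. E. (2003). Polynomial interior point cutting plane methods. *Optimization Methods and Software* 18, 507–534.

Nemirovski, A. S. and D. B. Yudin (1983). *Problem Complexity and Method Efficiency in Optimization*. Wiley.

Nesterov, Y. (1995). Complexity estimates of some cutting plane methods based on the analytic barrier. *Mathematical Programming* 69, 149–176.

Schneider, P. (2026). Covariate-indexed inclusion probabilities on unbalanced panels. arXiv preprint, November 2026.

Sonnevend, G. (1988). New algorithms in convex programming based on a notion of "centre" (for systems of analytic inequalities) and on rational extrapolation. In *Trends in Mathematical Optimization*, 311–326. Birkhäuser.

Vaidya, P. M. (1996). A new algorithm for minimizing convex functions over convex sets. *Mathematical Programming* 73, 291–341.

Ye, Y. (1997). *Interior Point Algorithms: Theory and Analysis*. Wiley.

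Zimmert, J., N. Agarwal and S. Kale (2022). Pushing the efficiency-regret Pareto frontier for online learning of portfolios and quantum states. *Conference on Learning Theory*. arXiv:2202.02765.
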